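\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=60pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Fine}{\mathsf F}
\newcommand{\Prop}{\mathsf P}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Recurrence and shape of logarithmically reinforced random walks on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

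\begin{document}

\begin{abstract}
We study the edge-reinforced random walk on $\Z^2$ in which an edge crossed $k$ times has weight $w(k)$, with $w(0)=1$. For the once-reinforced walk, where $w(k)=\beta$ for all $k\geq1$, Beffara and Sidoravicius conjectured that large $\beta$ leads to recurrence and to a limit shape of radius $n^{1/3}$. We treat weights that exceed these by only a power of a logarithm, such as $w(k)=\max\{\beta,(\log k)^p\}$. For fixed large $p$ and $\beta$, we prove that the walk is almost surely recurrent and that its range has radius of exact order $(n/w(n))^{1/3}$. Moreover, at all large times the range agrees with a dilate of the limit shape of the Eden model, and the local times agree with the cone over it, up to a relative error that tends to zero as $\beta\to\infty$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Description of the model}
We study the edge-reinforced random walks of sequence type introduced by Davis~\cite{Davis}. Fix a nondecreasing sequence $(w(k))_{k\geq0}$ with $w(0)=1$, and write $\beta:=w(1)$. The walk $(X_n)_{n\geq0}$ on $\Z^2$ starts at $X_0=0$. If $N_n(e)$ is the number of crossings of the undirected edge $e$ in the first $n$ steps, then
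\begin{align*}
 \P(X_{n+1}=y\mid X_0,\ldots,X_n)=\frac{w(N_n(\{X_n,y\}))}{\sum_{z\sim X_n}w(N_n(\{X_n,z\}))}\quad\text{for }y\sim X_n.
\end{align*}
The choice $w(k)=\beta$ for all $k\geq1$ is the \emph{once-reinforced random walk}. For large $\beta$, Beffara and Sidoravicius conjectured that it is trapped by its own range: it should be recurrent, and its range should have radius of order $n^{1/3}$ and a limit shape. See \cite[Conjecture~7]{Beffara}, \cite[Section~2]{Kozma} and \cite[Section~1.1]{EK}. Recurrence on $\Z^2$ is not known for any $\beta>1$.

The random walk excited to the center was proposed as a simplified model of this trapping. Its shape theorem was recently proved by Nguyen~\cite{Nguyen}, by Singh~\cite{Singh}, and for general norms by Bou-Rabee, Nguyen, Peres and Singh~\cite{BNPS}. In that model the inward drift is part of the transition rule. A reinforced walk has a translation-invariant rule, so any confinement has to be produced by the walk itself.

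We prove that this confinement occurs as soon as the weights grow like a power of a logarithm. Set $p_0:=10^7$, a value that we have not tried to optimize, and put $w(s):=w(\lceil s\rceil)$ for real $s$. We assume that, for some $A\geq1$,
\begin{align}
 w(k)\geq(\log k)^{p_0}\quad\text{and}\quad w(2\beta k^2)\leq A\,w(k)\quad\text{for all integers }k\geq1.
 \label{eq:w}
\end{align}
For $p\geq p_0$, the main example is
\begin{align}
 w(k)=\max\{\beta,(\log k)^p\}\quad\text{for }k\geq1.
 \label{eq:example}
\end{align}
It satisfies \eqref{eq:w} with $A$ depending only on $p$, as does $\beta+(\log k)^p$.

\subsection{Main result}
Let $\Rcal_n:=\{X_0,\ldots,X_n\}$ and $\ell_n(x):=\sum_{j<n}\1_{\{X_j=x\}}$. Let $\mu$ be the time constant of first-passage percolation on $\Z^2$ with independent exponential passage times of mean one. It is a norm on $\R^2$, and
\begin{align*}
 \Bcal:=\{z\in\R^2:\mu(z)\leq1\}
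\end{align*}
is the limit shape of the Eden model \cite{Richardson,ADH}. We denote its area by $|\Bcal|$.

\begin{theorem}[Recurrence and shape]\label{thm:main}
For every $A\geq1$ and $\delta\in(0,1)$, there are $\beta_0=\beta_0(A,\delta)$ and $C=C(A)$ with the following property. If $w$ satisfies \eqref{eq:w} and $\beta\geq\beta_0$, then almost surely:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The walk visits every vertex of $\Z^2$ infinitely often.
\item There are random radii $r_n$ such that, for all large $n$,
\begin{align}
 (1-\delta)r_n\Bcal\cap\Z^2\subset\Rcal_n\subset(1+\delta)r_n\Bcal
 \quad\text{and}\quad
 C^{-1}\leq\frac{r_n}{(n/w(n))^{1/3}}\leq C.
 \label{eq:shape}
\end{align}
\item If $w(k)\sim(\log k)^p$ as $k\to\infty$, then one can take
\begin{align*}
 r_n=\left(\frac{3^{p+1}n}{4|\Bcal|(\log n)^p}\right)^{1/3},
 \quad\text{and}\quad
 \max_{x\in\Z^2}\left|\frac{\ell_n(x)}{4w(r_n)}-\bigl(r_n-\mu(x)\bigr)_+\right|\leq\delta r_n
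\end{align*}
for all large $n$.
\end{enumerate}
\end{theorem}

The order of the limits matters here. When $\beta$ is nearly as large as the number of steps, the walk mixes on its range between two discoveries, and the range is close to an Eden cluster; this is explained in \cite[Section~1.1]{EK}. In Theorem~\ref{thm:main}, $\beta$ is fixed and $n\to\infty$. The number of discoveries made during one passage across the range then tends to infinity, and arbitrarily large atypical regions appear along its boundary.

The theorem does not cover the once-reinforced walk itself. Our proof loses a small factor at each scale, and the growth of $w$ is what makes these losses summable. Nor do we prove that the rescaled range converges for fixed $\beta$: part (ii) places all its limit points between $(1-\delta)\Bcal$ and $(1+\delta)\Bcal$. The argument is specific to dimension two.

Two classes of reinforcement sequences are well understood. If $\sum_k1/w(k)<\infty$, the walk is eventually confined to one edge \cite{LT}. If $w$ is linear, the walk is a mixture of Markov chains; it is recurrent in every dimension for strong reinforcement \cite{ACK,ST}, and always recurrent on $\Z^2$ \cite{SZ}. No such representation is available for \eqref{eq:example}. We refer to \cite{Pemantle} for a survey.

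For the once-reinforced walk, recurrence at large $\beta$ is known on certain trees \cite{KS} and on the product of $\Z$ with a finite graph \cite{KSS}. Elboim and Kozma \cite{EK} proved transience on $\Z^d$ for $d\geq6$ and $\beta$ close to one. Bou-Rabee and Peres \cite{BP}, improving on Collevecchio and Tarr\`es \cite{CT}, proved the lower bound $cn^{d/(d+1)}$ for the expected size of the range. The matching upper bound is open, and the upper bound is also the main difficulty in Theorem~\ref{thm:main}. Shape theorems are known for growth models inspired by this walk \cite{DGHS} and for the planar rotor walk \cite{BPEuler}. The latter proof rests on an abelian property, which reinforced walks on undirected edges do not have.

\subsection{Strategy of the proof}
If local time accumulated at the same rate at all visited sites, the range would be a ball of first-passage percolation. We show that these rates are nearly equal at every scale.
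\begin{itemize}[leftmargin=10pt]
\item In Section 2, we show that Harnack inequalities for the current network of crossed edges pass to the increments of the local times (see Proposition~\ref{prop:transfer}). As in \cite{Nguyen,BNPS}, the test function is built from a Green function, but here it changes with the network. We bound its changes by rank-one updates and the Cauchy--Schwarz inequality, an idea used for exit times in \cite[Section~2]{BP}. As in \cite{EK}, supermartingales replace independence between distant boxes.

\item In Section 3, we carry out a deterministic renormalization step that tolerates a bounded number of bad regions, in the general style of \cite{BK} (see Proposition~\ref{prop:step}). A constant loss at each scale would be fatal, and a Harnack inequality with constant close to one can fail where two parts of the range collide. The key observation is that Dirichlet energy is monotone in time, so that such failures occur at only a few places during the whole history of a box (see Proposition~\ref{prop:sync}).

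\item In Section 4, we start the induction by comparison with first-passage percolation (see Proposition~\ref{prop:base}), estimate the probability of bad regions, and prove Theorem~\ref{thm:main}. Classical estimates for planar networks are collected in the appendix.
\end{itemize}

\section{Preliminary results}

\subsection{Notation and continuous time}
We write $|\cdot|$ for the $\ell^\infty$ norm and measure distances in this norm. A \emph{box} is a set $B(x,r):=\{y\in\Z^2:|y-x|\leq r\}$. Put $\alpha:=\mu((1,0))\in(0,1]$ and $\norm z:=\mu(z)/\alpha$. By lattice symmetry and convexity, $|z|\leq\norm z\leq2|z|$.

Constants $C,c$, and the meaning of ``large'', depend only on $A$ and on parameters declared to be fixed. They do not depend on $\beta$. By \eqref{eq:w}, for real $s\geq1$ and fixed $q$,
\begin{align}
 w\bigl((2\beta s)^q\bigr)\leq Cw(s)\quad\text{and}\quad w(s)\leq C\beta(\log2s)^C.
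 \label{eq:slow}
\end{align}

Let $\Pi_{xy}$ be independent Poisson processes of rate one, indexed by the directed edges. We run the walk in continuous time and denote it by $(Y_t)$. Let $L_t(x)$ be the time spent at $x$ up to time $t$. From now on $N_t(e)$ counts the crossings of $e$ up to the continuous time $t$, and $c_t(e):=w(N_t(e))$. The process is defined by requiring that the number of jumps from $x$ to $y$ up to time $t$ be
\begin{align}
 \Pi_{xy}\Bigl(\int_0^tc_s(\{x,y\})\,\mathrm dL_s(x)\Bigr).
 \label{eq:clock}
\end{align}
Its jump chain is $(X_n)$, and it does not explode since $\sum_k1/w(k)=\infty$. For $J=[s,t]$, we write $L_J=L_{s,t}:=L_t-L_s$. Let $\tau(x)$ be the time of the first visit to $x$, and let
\begin{align*}
 \sigma_h(S):=\inf\{t:L_t(x)\geq h\text{ for all }x\in S\}.
\end{align*}
These times may be infinite. We put $L_\infty:=\lim_tL_t$ and $L_{\infty,\infty}:=0$; our estimates extend to $t=\infty$ by monotone convergence.

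The \emph{parent} of a visited site $y\neq0$ is the site from which it was first entered. This defines ancestors and descendants. A \emph{path of descent} is a path in which each site is the parent of the next. Let $T_{xy}$ be the first point of $\Pi_{xy}$. Since $w(0)=1$, the edge $\{x,y\}$ is crossed before $L_t(x)$ exceeds $T_{xy}$, and
\begin{align}
 L_{\tau(y)}(x)=T_{xy}\quad\text{if $x$ is the parent of $y$}.
 \label{eq:parent}
\end{align}

Let $G_t$ be the connected network formed by the visited sites and the crossed edges, with conductances $c_t$. Its Laplacian is $\Delta_tu(x):=\sum_yc_t(\{x,y\})(u(y)-u(x))$, where the sum is over crossed edges only. A function on $G_t$ is \emph{harmonic in $B$} if $\Delta_tu=0$ at all visited sites of $B$.

\subsection{A polynomial bound for local times}
In this subsection and the next, we define two kinds of atypical boxes. Both definitions apply to boxes whose radius $\rho$ is a large power of two.

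A box of radius $\rho$ is \emph{irregular} if $|\Pi_{yz}(s)-s|>s^{2/3}+\rho^{1/100}$ for some $s\geq0$ and some edge $\{y,z\}$ that meets it. Otherwise it is \emph{regular}. By Chernoff's bound at integer values of $s$, a box is irregular with probability at most $\exp(-\rho^c)$. If $e=\{y,z\}$ meets a regular box and $H\geq\rho^{1/60}$, then \eqref{eq:clock} gives
\begin{align}
 \begin{aligned}
 L_t(y)\geq H&\quad\Longrightarrow\quad N_t(e)\geq H/2,\\
 \max\{L_t(y),L_t(z)\}\leq H&\quad\Longrightarrow\quad N_t(e)\leq4Hc_t(e)\ \text{ and }\ c_t(e)\leq Cw(H).
 \end{aligned}
 \label{eq:cond}
\end{align}
For the last inequality, note that $N\leq4Hw(N)$ implies $N\leq C(\beta H)^2$, and use \eqref{eq:slow}.

\begin{lemma}\label{lem:poly}
Let $r$ be large, and suppose that no box with center $z$ and radius at least $r$ is irregular. If $L_t(z)\leq r$, then $L_t(y)\leq(r+|y-z|)^{36}$ for all $y\in\Z^2$.
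\end{lemma}

\begin{proof}
Otherwise, replace $t$ by the first time at which equality holds for some $y$. Put $\rho:=r+|y-z|$, $H:=(6\rho)^{36}$ and $B:=B(z,4\rho)$. Then $L_t\leq H$ on $B^+:=B(z,4\rho+1)$. For $s\leq t$ and edges meeting $B$, define $\hat c_s:=\max\{c_s,w(\rho)\}$. By \eqref{eq:slow} and \eqref{eq:cond}, we have $w(\rho)\leq\hat c_s\leq Cw(\rho)$, and $\hat c_s(e)=c_s(e)$ once an endpoint of $e$ has local time $4\rho$.

Divide $[0,t]$ into at most $C\rho^8$ intervals $J$, inside each of which every $\hat c_s(e)$ stays within a factor $1+\rho^{-6}$ of a constant $\hat c^J(e)$. Let $M_J:=\sum_{x\in B^+}L_J(x)$. By \eqref{eq:clock}, the number of jumps from $x$ along $e$ during $J$ is
\begin{align*}
 \hat c^J(e)L_J(x)+O\bigl(w(\rho)(\rho^{-6}M_J+H^{2/3})\bigr).
\end{align*}
The numbers of jumps into and out of a site differ by at most one. Hence the Laplacian of $L_J$ for the conductances $\hat c^J$ is bounded on $B$ by the same error term.

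The Green function of $B$ for these conductances is at most $C\rho/w(\rho)$. Thus $L_J$ differs on $B$ from a nonnegative $\hat c^J$-harmonic function $u$ by at most $C\rho^3(\rho^{-6}M_J+H^{2/3})$. By Lemma~\ref{lem:net}(i) and (iii), $u(y)\leq Cu(z)$. Summing over $J$, we obtain
\begin{align*}
 \rho^{36}=L_t(y)\leq Cr+C\rho^{-1}H+C\rho^{11}H^{2/3}\leq C\rho^{35},
\end{align*}
which is impossible for large $r$.
\end{proof}

\subsection{From harmonic functions to local times}
Let $B$ be a box of radius $\rho$, and put
\begin{align*}
 \Lambda=\Lambda(\rho):=w(\rho)^{1/100}\geq(\log\rho)^{10^5}.
\end{align*}
Let $\Res_t$ denote effective resistance in $G_t$ after all sites outside $B$ are merged into one vertex $\partial$. Let $y\in B$, and let $\nu:B\to\{0\}\cup[1/\Lambda,2]$ be supported on at most $\Lambda$ sites. Write $\langle\nu,u\rangle:=\sum_z\nu(z)u(z)$. The pair $(y,\nu)$ is \emph{admissible at time $t$} if $y$ and the support of $\nu$ have been visited and:
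\begin{enumerate}[label=(\alph*)]
\item there is $y'$ with $\nu(y')\geq1$ and $\Res_t(y,y')\leq\Lambda/w(\rho)$, and every other site $z$ in the support of $\nu$ satisfies $\Res_t(z,\partial)\leq\Lambda/w(\rho)$;
\item $u(y)\leq\langle\nu,u\rangle$ for every nonnegative function $u$ on $G_t$ that is harmonic in $B$.
\end{enumerate}
We call $B$ \emph{noisy} if the inequality
\begin{align}
 L_{s,t}(y)\leq(1+\Lambda^{-1})\langle\nu,L_{s,t}\rangle+\rho/\Lambda
 \label{eq:transfer}
\end{align}
fails for some $s<t$ with $\max_BL_t\leq e^{\sqrt\rho}$ and some pair that is admissible throughout $[s,t)$. In a box that is not noisy, we may therefore apply \eqref{eq:transfer} to pairs and intervals chosen after seeing the whole trajectory.

\begin{proposition}\label{prop:transfer}
If boxes $B_1,\ldots,B_n$ have large radii $\rho_1,\ldots,\rho_n$ and mutual distances at least $3$, then the probability that all of them are noisy is at most $\prod_ie^{-\rho_i}$.
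\end{proposition}

\begin{proof}
We first consider one box $B$. Round the nonzero values of $\nu$ up to integer powers of $1+\Lambda^{-2}$. This preserves (a) and (b). Fix a rounded pair $(y,\nu)$, and consider a period during which (a) and (b) hold.

\emph{The test function.} Add to the merged network an edge of conductance $g:=w(\rho)/\Lambda^3$ from $y$ to $\partial$. Let $\Gamma_t$ be the Green function of this network, grounded at $\partial$. Put $f:=\nu-\1_y$ and $V_t:=\Gamma_tf$, with $V_t=0$ outside $B$. By (a), $\Gamma_t(z,z)\leq2/g$ for $z=y$ and for $z$ in the support of $\nu$. Also $\Gamma_t(y,y)-\Gamma_t(y,y')\leq\Res_t(y,y')$. Hence
\begin{align}
 |V_t|\leq\frac{8\Lambda^4}{w(\rho)},\qquad 0\leq\langle f,V_t\rangle\leq\frac{32\Lambda^5}{w(\rho)},\qquad gV_t(y)\geq-\Lambda^{-2}.
 \label{eq:V}
\end{align}
We claim that, at every visited site,
\begin{align}
 \Delta_tV_t\geq(1-\Lambda^{-2})\1_y-\nu.
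 \label{eq:sub}
\end{align}
In $B$, this follows from \eqref{eq:V} and $\Delta_tV_t=-f+gV_t(y)\1_y$. Let $b\notin B$ be visited. If $V_t(y)\geq0$, then $V_t\geq0$ by the minimum principle, so $\Delta_tV_t(b)\geq0$. If $V_t(y)<0$, let $u$ be harmonic in $B$ and equal to $\1_b$ outside $B$. By the symmetry of $\Delta_t$ and (b),
\begin{align*}
 \Delta_tV_t(b)=-\sum_{z\in B}u(z)\Delta_tV_t(z)=\langle\nu,u\rangle-u(y)-gV_t(y)u(y)\geq0.
\end{align*}

\emph{Changes of the test function.} Suppose that the walk jumps from $a$ to $b$ at time $t$. The \emph{correction} of this jump is $|V_t(b)-V_{t-}(b)|$ if the edge had been crossed before, and $|V_t(b)-V_{t-}(a)|$ otherwise. It is zero if the edge does not meet $B$. It is also zero if $b$ is a new site of $B$, since attaching a leaf changes no potential.

In the remaining cases, a conductance between two vertices of the merged network increases from $c\geq0$ to $c+\xi$. Let $\varrho$ be the effective resistance between them before the jump, with the added edge included, and let $v:=V_{t-}(a)-V_{t-}(b)$. The rank-one update formula gives
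\begin{align*}
 V_t-V_{t-}=-\frac{\xi v}{1+\xi\varrho}\,\Gamma_{t-}(\1_a-\1_b),\qquad
 \langle f,V_{t-}\rangle-\langle f,V_t\rangle=\frac{\xi v^2}{1+\xi\varrho}.
\end{align*}
Here $|\Gamma_{t-}(\1_a-\1_b)|\leq\varrho$ by the maximum principle. So the square of the correction is at most $\theta$ times the decrease of $\langle f,V\rangle$, where
\begin{align*}
 \theta:=\frac1c-\frac1{c+\xi}\ \text{ for a repeated crossing},\qquad\theta:=4(1+\varrho)\ \text{ for a first crossing}.
\end{align*}
In the first case we used $\varrho\leq1/c$. In the second, the correction is at most $2|v|$ and $\xi\geq1$.

The values of $\theta$ for repeated crossings sum to at most one on each edge. For a first crossing, $\varrho$ is at most the graph distance between $a$ and $b$ in the merged network without the added edge. This distance is infinite at most once, namely at the first exit from $B$, and then $\varrho\leq C\rho^2$. For $k\geq1$, keep only the edges whose endpoints were disconnected or at distance at least $k$ when they were first crossed. They form a planar graph with at most $C\rho^2$ edges and no cycle of length at most $k$. It has at most $C\rho^2/k$ bounded faces, and each kept edge with finite distance created one. Thus $\sum\theta\leq C\rho^2\log\rho$. By the Cauchy--Schwarz inequality and \eqref{eq:V}, the sum $P_t$ of all corrections up to time $t$ satisfies
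\begin{align}
 P_t\leq C\bigl(\rho^2\log\rho\cdot\Lambda^{-95}\bigr)^{1/2}\leq\rho/(8\Lambda).
 \label{eq:pump}
\end{align}

\emph{The supermartingales.} Put $\eta:=\Lambda^{93}$, $\Phi_t:=1-\eta V_t$ and $U:=(1+2\Lambda^{-2})\nu-(1-2\Lambda^{-2})\1_y$. By \eqref{eq:V} and \eqref{eq:sub}, we have $|\Phi_t-1|\leq\Lambda^{-2}$ and $\Delta_t\Phi_t\leq\eta U\Phi_t$. Let $s_i$ be the first time at which $\sum_{z\in B}L_t(z)=i/\Lambda$. If (a) and (b) hold at time $s_i$, count corrections from that time and define
\begin{align*}
 Z_t:=\frac{\Phi_t(Y_t)}{\Phi_{s_i}(Y_{s_i})}\exp\bigl(-\eta\langle U,L_{s_i,t}\rangle-2\eta P_t\bigr)\quad\text{for }t\geq s_i,
\end{align*}
stopped when (b) first fails. Put $Z_t:=1$ before $s_i$, and for all $t$ if (a) or (b) fails at $s_i$.

At a jump from $a$ to $b$, the product $\Phi_t(b)e^{-2\eta(P_t-P_{t-})}$ is at most $\Phi_{t-}(b)$ for a repeated crossing, and at most $\Phi_{t-}(a)$ for a first crossing. The drift of $Z$ is therefore at most $Z_t(\Delta_t\Phi_t/\Phi_t-\eta U)(Y_t)\leq0$. Hence $Z$ is a nonnegative supermartingale.

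Suppose that \eqref{eq:transfer} fails on $[s,t]$, and let $s_i$ be the first of these times after $s$. Then $L_{s,s_i}(y)\leq1/\Lambda$, so $-\langle U,L_{s_i,t}\rangle\geq\rho/(2\Lambda)$. By \eqref{eq:pump}, $Z_t\geq\exp(\rho\Lambda^{90})$. The number of relevant triples $(y,\nu,i)$ is at most
\begin{align*}
 (C\rho^2\Lambda^3)^{\Lambda+2}e^{\sqrt\rho}\leq\exp(\rho\Lambda^2).
\end{align*}
The average $Z^B$ of the corresponding supermartingales thus starts at one, and reaches $e^\rho$ if $B$ is noisy. Stop it when it does.

The process $Z^B$ changes only while the walk is in $B$ or crosses an edge meeting $B$. At any position of the walk, at most one of the processes $Z^{B_i}$ can change. Their product is therefore a nonnegative supermartingale, and the maximal inequality completes the proof.
\end{proof}

We call a box \emph{faulty} if it is irregular or noisy.

\section{Renormalization of the local times}\label{sec:ren}

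\subsection{Coarse and fine bounds}
We say that the \emph{coarse bounds} hold at $x$, at scale $r$ and with constant $\Theta$, if:
\begin{enumerate}[label=(C\arabic*)]
\item $L_{\tau(y)}(x)\geq r/\Theta$ for every descendant $y$ of $x$ with $|y-x|\geq r$;
\item for every $t<\infty$, $L_t(x)\geq\Theta r$ implies $L_t\geq r$ on $B(x,r)$.
\end{enumerate}
Thus the range advances by a distance of order $r$ while the local time at $x$ increases by $r$. The fine bounds record the speed of this advance, measured by the local times of sites near the front.

The \emph{base} of an oriented segment $I\subset\R^2$ is the coordinatewise integer part of its starting point. Its \emph{trace} $\widehat I$ is the connected set of sites within distance one of $I$. Its lengths in the two norms are $|I|$ and $\norm I$. We say that the \emph{fine bounds} $\Fine(h,l,W,\eps)$ hold at $x$ if:
\begin{enumerate}[label=(F\arabic*)]
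\item Every path of descent from $x$ that ends on first reaching $\{z:\norm{z-x}\geq W\}$ contains edge-disjoint subpaths, the $i$th going from $a_i$ to $b_i$ inside $B(a_i,l)$, such that
\begin{align*}
 \sum_i\bigl(L_{\tau(b_i)}(a_i)-h\bigr)\geq(\alpha-\eps)W.
\end{align*}
\item Every segment $I$ with base $x$ and $\norm I\leq W$ can be cut into consecutive segments $I_i$, with bases $y_i$ and $|I_i|\leq l$, such that
\begin{align*}
 \sum_i\bigl(L_{t_{i-1},t_i}(y_i)+h\bigr)\leq(\alpha+\eps)W,\quad\text{where }t_0:=0,\ t_i:=\sigma_h(\widehat I_1\cup\cdots\cup\widehat I_i).
\end{align*}
\end{enumerate}
In (F1) we always discard the terms that are not positive. The $i$th term is then $L_{J_i}(a_i)$, where the intervals $J_i:=[\sigma_h(\{a_i\}),\tau(b_i)]$ have disjoint interiors. In (F2) there are at most $(\alpha+\eps)W/h$ terms.

Fix $\eps\in(0,\alpha/4)$, and set
\begin{align*}
 l_j:=(j!)^2,\quad W_j:=l_{j+300},\quad\eps_j:=\eps-j^{-1/2},\quad\Fine_j:=\Fine(l_{j-1},l_j,W_j,\eps_j).
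\end{align*}
Put $D:=10^6$, $M:=2D$ and $\Theta_0:=1000/\alpha$. Let $\Theta\geq\Theta_0$ be the absolute constant defined in the proof of Lemma~\ref{lem:heal}. We say that $\Prop(R)$ holds at $x$ if the coarse bounds hold at $x$ with constant $\Theta$ at all scales in $[R^{1/10},R]$, and $\Fine_j$ holds at $x$ whenever $R^{9/10}\leq W_j\leq R$.

\begin{proposition}\label{prop:step}
Let $R$ be large, $R^D\leq R'\leq R^{D^2}$ and $\Omega:=B(x_0,R'^2/2)$. Suppose that no box with center in $\Omega$ and radius at least $R^{1/2}$ is faulty. Suppose also that there is a set $\Dcal$ of at most $M$ sites, containing the origin, such that $\Prop(R)$ holds at every site of $\Omega$ at distance at least $10R^2$ from $\Dcal$. Then $\Prop(R')$ holds at $x_0$.
\end{proposition}

This statement is deterministic. We assume its hypotheses throughout the rest of this section.

\subsection{Thick paths}
Put $c_*:=w(R)$, $\lambda:=(\log R)^{10^4}$ and $\kappa:=1/(10\Theta^3)$. A time $t$ is \emph{early} if $\min_\Omega L_t\leq R'^2$. At early times, Lemma~\ref{lem:poly} and \eqref{eq:cond} give $L_t\leq R'^{200}$ and $c_t\leq Cc_*$ throughout $B(x_0,R'^3)$.

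A box in $\Omega$ is \emph{heavy} at time $t$ if $L_t\geq R^{1/100}$ on it. By \eqref{eq:cond}, all its edges have then been crossed and have conductance at least $c_*/C$. A lattice path is \emph{$s$-thick} if $B(z,s)$ is heavy for each of its sites $z$. So Lemma~\ref{lem:net} applies to $G_t$ at early times, and heavy boxes are full in the sense of the appendix. We use the notation $\Ecal$ for energy divided by $c_*$, and $\bar v(z,s)$ for the mean of $v$ over $B(z,s)$.

For $R^{1/2}\leq\rho\leq R'^2$, we have $\Lambda(\rho)\geq\lambda^5$ and $w(\rho)\leq Cc_*$. Hence the resistance bounds in the definition of admissibility hold whenever those resistances are at most $\lambda/c_*$.

\begin{lemma}\label{lem:harnack}
Fix $K\geq1$, and let $R^{1/2}\leq s\leq R'$. Suppose that at time $t$ an $s$-thick path of diameter at most $Ks$ joins $y$ to $y'$. Then, for every early time $t'\geq t$,
\begin{align*}
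 L_{t,t'}(y)\leq2L_{t,t'}(y')+s/\lambda.
\end{align*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:net}(i) and (iv), there is a constant $K'$ such that, at all times in $[t,t']$, every nonnegative function harmonic in $B(y,K's)$ satisfies $u(y)\leq\frac32u(y')$. The resistance between $y$ and $y'$ is at most $C(\log R)^2/c_*$. Apply \eqref{eq:transfer} with $\nu=\frac32\1_{y'}$ in a box with center $y$ and radius in $[K's,2K's]$.
\end{proof}

A set is \emph{controlled up to scale $S$} if the coarse bounds hold with constant $\Theta$ at all its sites and all scales in $[R^{1/10},S]$. Inside such a set, the following facts hold for $r,h,l\in[R^{1/9},S]$.
\begin{enumerate}[label=(T\arabic*)]
\item Once a descendant of $a$ at distance at least $r$ is visited, $B(a,r/\Theta^2)$ is heavy. This follows from (C1) and (C2).
\item Once $L_t(b)\geq h$, every path of descent ending at $b$ is $\kappa h$-thick. Indeed, $B(b,h/\Theta)$ is heavy by (C2), and (T1) applies to the ancestors at distance at least $h/(2\Theta)$ from $b$.
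\item Each term in (F1) is at most $\Theta l$, and the sites $a_i$ are more than $h/\Theta$ apart. Both claims follow from (C2), since $L_{\tau(b_i)}$ vanishes at $b_i$ and at its descendants. In particular, there are at most $C(W/h)^2$ terms.
\end{enumerate}

We have no information about $G_t$ at scales below $R^{1/10}$. The next lemma shows that every long path in $G_t$ is nevertheless well connected to a large heavy box.

\begin{lemma}\label{lem:path}
Let $s\geq R^{1/2}$. Suppose that $B(x,3s)\subset\Omega$ is controlled up to scale $s$ and does not contain the origin. Let $t$ be early, let $\gamma$ be a path in $G_t$ from $x$ to distance at least $s$, and let $v$ be a function on $G_t$. Then there are $p\in\gamma$ and $z\in(\lfloor\kappa s\rfloor\Z)^2$ such that $B(z,2\kappa s)\subset B(x,3s)$ is heavy and
\begin{align*}
 |v(p)-\bar v(z,\kappa s)|\leq C\,\Ecal(v;B(x,3s))^{1/2}.
\end{align*}
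\end{lemma}

\begin{proof}
Put $s_j:=2^{j-n}s$, with $n$ chosen so that $s^{1/4}\leq s_0<2s^{1/4}$. Let $p\in\gamma\cap B(x,s)$. Following the ancestors of $p$, let $a_j$ be the first one at distance at least $s_j$ from $p$. Any site between $a_j$ and $a_{j+1}$ is at distance at least $s_j/2$ from $p$ or from $a_j$. By (T1), this portion of the ancestral path is $5\kappa s_j$-thick. Lemma~\ref{lem:net}(ii) and (iv) give
\begin{align*}
 |\bar v(a_j,\kappa s_j)-\bar v(a_{j+1},\kappa s_{j+1})|\leq C\,\Ecal(v;B(p,3s_j))^{1/2}\quad\text{for }0\leq j<n.
\end{align*}
Each site of $B(a_0,\kappa s_0)$ is joined to $p$ by at most $Cs_0^2$ crossed edges in $B(p,3s_0)$. Their conductances are at least $\beta\geq c_*s^{-1/4}$, by \eqref{eq:slow}. Hence
\begin{align*}
 |v(p)-\bar v(a_0,\kappa s_0)|\leq Cs^{3/8}\,\Ecal(v;B(p,3s_0))^{1/2}.
\end{align*}

Choose $p_i\in\gamma$ with $|p_i-x|=i$, for $1\leq i\leq s$. An edge lies in at most $Cs_j$ of the boxes $B(p_i,3s_j)$. The average over $p=p_i$ of $|v(p)-\bar v(a_n,\kappa s)|$ is therefore at most
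\begin{align*}
 C\Bigl(s^{3/8}(s_0/s)^{1/2}+\sum_{j<n}(s_j/s)^{1/2}\Bigr)\Ecal(v;B(x,3s))^{1/2}\leq C\,\Ecal(v;B(x,3s))^{1/2}.
\end{align*}
Take $p$ for which this difference is at most the average, and let $z$ be a grid point within $\kappa s$ of $a_n$. Since $B(a_n,3\kappa s)$ is heavy, Lemma~\ref{lem:net}(ii) completes the proof.
\end{proof}

\subsection{Synchronization of nearby local times}
In this subsection, $m$ is larger than a suitable constant, and we assume that
\begin{align}
 \begin{gathered}
 m\leq(\log R)^3,\qquad R^{3/4}\leq W\leq R',\\
 B(x,50W)\subset\Omega\setminus\{0\}\text{ is controlled up to scale }50W.
 \end{gathered}
 \label{eq:setting}
\end{align}

\begin{proposition}\label{prop:sync}
Let $W/m^{400}\leq l'\leq W/m$ and $t_*:=\sigma_W(B(x,2W))$. There is a set $\Xcal$ of at most $m^{123}$ sites with the following property. Let $J_i\subset[0,t_*]$ be at most $m^{900}$ intervals with disjoint interiors. Let $y_i\in B(x,3W/2)$ be at distance at least $5l'$ from $\Xcal$. Suppose that, at the start of $J_i$, an $l'/m^4$-thick path in $B(y_i,2l')$ joins $y_i$ to $y_i'$. Then
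\begin{align*}
 \sum_i|L_{J_i}(y_i)-L_{J_i}(y_i')|\leq W/m.
\end{align*}
\end{proposition}

\begin{proof}
All times $t\leq t_*$ are early. We use the maximum principle in the following form: if $\Delta_tu\geq0$ in a box that does not contain the origin, then each visited site $y$ of the box is joined to its complement by a path in $G_t$ on which $u\geq u(y)$.

\emph{Step 1: an upper bound for harmonic functions.} Let $Z_t$ be the set of $z\in(\lfloor\kappa W\rfloor\Z)^2$ for which $B(z,2\kappa W)\subset B(x,8W)$ is heavy. This set increases with $t$ and has at most $C$ elements. Let $u>0$ be harmonic in $B(x,20W)$. Take a path given by the maximum principle from a site that maximizes $u$ on $B(x,5W)$, and apply Lemma~\ref{lem:path} to $\log u$ with $s=W$. With Lemma~\ref{lem:net}(i) and (iii), this yields
\begin{align}
 \max_{B(x,5W)}u\leq C\sum_{z\in Z_t}u(z).
 \label{eq:sup}
\end{align}

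\emph{Step 2: reduction to finitely many functions.} Put $s:=W/m^6$. The grid $(\lfloor\kappa s\rfloor\Z)^2$ has at most $m^{13}$ points in $B(x,3W)$. Let $S_t$ be the set of those $z$ for which $B(z,2\kappa s)\subset B(x,3W)$ is heavy.

In a heavy box, Lemma~\ref{lem:net}(i) and (iii) give a Harnack inequality, and hence a H\"older estimate. So we can choose a constant $C_1\geq400$ such that every $[0,1]$-valued function harmonic in the heavy box $B(z,2\kappa s)$ oscillates by at most $m^{-2}$ on $Q_z:=B(z,s/m^{C_1})$.

For $z\in S_t$, let $\varphi_z^t$ be the function on $G_t$ that equals one on $Q_z$, vanishes on $Q_{z'}$ for $z'\in S_t\setminus\{z\}$ and outside $B(x,4W)$, and is harmonic elsewhere. Comparison with a cutoff function around $Q_z$ shows that its total energy satisfies $\Ecal_t(\varphi_z^t)\leq C$.

The function $\psi:=1-\sum_z\varphi_z^t$ takes values in $[0,1]$, vanishes on the boxes $Q_z$, and is subharmonic in $B(x,4W)$. By Lemma~\ref{lem:net}(i), $\Ecal(\psi;B(x,3W))\leq C$. For a visited site $y\in B(x,2W)$, take a path from $y$ to the complement of $B(x,4W)$ on which $\psi\geq\psi(y)$. It contains the centers of at least $m^6/10$ disjoint boxes of radius $3s$ in $B(x,3W)$. One of them carries energy at most $Cm^{-6}$. Applying Lemma~\ref{lem:path} and Lemma~\ref{lem:net}(ii) there, we get $\psi(y)\leq Cm^{-3}\log m\leq m^{-2}$.

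Consequently, if $u$ is harmonic in $B(x,4W)$ and $0\leq u\leq1$ on $B(x,5W)$, then the maximum principle gives
\begin{align}
 \Bigl|u-\sum_{z\in S_t}u(z)\varphi_z^t\Bigr|\leq m^{-2}+\psi\leq2m^{-2}\quad\text{on }B(x,2W).
 \label{eq:modes}
\end{align}

\emph{Step 3: the exceptional set.} Divide $[0,t_*]$ into at most $m^{13}+1$ periods on which $S_t$ is constant. Fix a period and $z\in S_t$. For $t\leq t'$ in this period, the restriction of $\varphi_z^{t'}$ to $G_t$ has the same boundary values as $\varphi_z^t$. Since conductances only increase,
\begin{align}
 \Ecal_t(\varphi_z^{t'}-\varphi_z^t)=\Ecal_t(\varphi_z^{t'})-\Ecal_t(\varphi_z^t)\leq\Ecal_{t'}(\varphi_z^{t'})-\Ecal_t(\varphi_z^t).
 \label{eq:mono}
\end{align}
In particular, $\Ecal_t(\varphi_z^t)$ is nondecreasing. Divide the period into at most $Cm^{48}$ stages on which it varies by at most $m^{-48}$. By \eqref{eq:cond}, only finitely many jumps along edges meeting $B(x,4W)$ occur before $t_*$. So each stage contains a time $t'$ after which there is no such jump in that stage.

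Tile $\Z^2$ by squares of side $\lfloor l'\rfloor$. Mark a tile if the edges meeting it contribute at least $m^{-48}$ to $\Ecal_{t'}(\varphi_z^{t'})$. Over all periods, all $z$ and all stages, at most $Cm^{13+13+48+48}$ tiles are marked. Let $\Xcal$ consist of one site of each marked tile, together with the grid points of Step 2. It has at most $m^{123}$ elements.

Let $y,y'$ be a pair as in the statement, at a time $t\leq t_*$ when the thick path is present. The box $B(y,3l')$ meets no marked tile and no $Q_z$. By \eqref{eq:mono}, $\Ecal_t(\varphi_z^t;B(y,3l'))\leq Cm^{-48}$ for every $z\in S_t$. Lemma~\ref{lem:net}(iv) then gives $|\varphi_z^t(y)-\varphi_z^t(y')|\leq Cm^8m^{-24}$. Combining this with \eqref{eq:sup} and \eqref{eq:modes}, we obtain
\begin{align}
 |u(y)-u(y')|\leq C_2m^{-2}\sum_{z\in Z_t}u(z)
 \label{eq:frozen}
\end{align}
for every nonnegative $u$ harmonic in $B(x,20W)$, where $C_2\geq1$ is a constant.

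\emph{Step 4: local times.} Let $B$ be a box with center $x$ whose radius is a power of two in $[20W,40W]$. By Lemma~\ref{lem:net}(iv), $\Res_t(y,y')\leq Cm^{16}(\log R)^2/c_*$. By (T1), the ancestors of each $z\in Z_t$ form a $\kappa^2W$-thick path until they leave $B$, so $\Res_t(z,\partial)\leq C(\log R)^2/c_*$. By \eqref{eq:frozen}, the pair $(y,\1_{y'}+C_2m^{-2}\1_{Z_t})$ is admissible, and so is the pair with $y$ and $y'$ exchanged.

Cut the intervals $J_i$ at the at most $C$ times at which $Z_t$ changes. By (C2) at scale $10W$, we have $L_{t_*}\leq CW$ on $B(x,8W)$. On each resulting interval $J$, \eqref{eq:transfer} gives
\begin{align*}
 |L_J(y)-L_J(y')|\leq C_2m^{-2}\sum_{z\in Z_{t_*}}L_J(z)+CW/\lambda.
\end{align*}
Since the intervals have disjoint interiors, the sum of these bounds is at most $CWm^{-2}+Cm^{900}W/\lambda\leq W/m$.
\end{proof}

\begin{lemma}\label{lem:coarsen}
Assume \eqref{eq:setting}, $h\leq l\leq m^2h$, $m^{200}\leq W/l\leq m^{400}$ and $0\leq\eps'\leq\alpha$. If $\Fine(h,l,W,\eps')$ holds at $x$, then so does $\Fine(l,ml,W,\eps'+C/m)$.
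\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:sync} with $l':=ml$. Note that $\kappa h\geq l'/m^4$ and $C(W/h)^2\leq m^{900}$. Call a site \emph{exceptional} if it is within $5l'$ of $\Xcal$.

For (F1), cut the path of descent into blocks, each ending when it first reaches distance $\lfloor l'\rfloor$ from its start. Let $n$ be the number of complete blocks; there may also be a final incomplete one. Let $\Sigma$ be the sum of $L_{\tau(b)}(a)$ over all blocks, where $a$ and $b$ are the first and last sites of the block. By (C1), $nl\leq C\Sigma/m$.

We discard two kinds of subpaths from the given family. At most $n$ of them are not contained in a block, and by (T3) these contribute at most $n\Theta l$. At most $Cm^{123}(l'/h)^2$ of them start at an exceptional site, and these contribute at most $Cm^{129}l\leq W/m$.

For each remaining subpath, (T2) shows that a $\kappa h$-thick path joins $a_i$ to the first site of its block at the start of $J_i$. Proposition~\ref{prop:sync} gives
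\begin{align*}
 \Sigma\geq(\alpha-\eps')W-2W/m-n\Theta l.
\end{align*}
Hence $\Sigma-(n+1)l\geq(\alpha-\eps'-C/m)W$, and the blocks are the required subpaths.

For (F2), group the segments $I_i$ into at most $2W/l'+1$ consecutive blocks of length at most $l'$. Put $t_0':=0$, and let $t_k'$ be the first time at which the traces of the first $k$ blocks have local time at least $l$. Let $y$ be the base of the $k$th block. We bound $L_{t_{k-1}',t_k'}(y)$, and may assume $t_{k-1}'<t_k'$. Then some site $z$ in the trace of this block has $L_{t_k'}(z)\leq l$. By (C2), $L_{t_k'}(y)\leq2\Theta l'$. So the blocks with an exceptional base contribute at most $Cm^{123}l'\leq W/m$.

For any other block, $[t_{k-1}',t_k']$ is divided into its intersections with the intervals $[t_{i-1},t_i]$ of the segments in that block, followed by one last interval. We compare $y$ with $y_i$ on the former and with $z$ on the latter. For the first segment, $y_i=y$. In all other cases, (C2) shows that the trace contains an $h/\Theta$-thick path between the two sites at the start of the interval.

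These intervals, over all blocks, have disjoint interiors. By Proposition~\ref{prop:sync}, the sum in (F2) for the blocks is at most
\begin{align*}
 (\alpha+\eps')W+2W/m+2l(2W/l'+1)\leq(\alpha+\eps'+C/m)W.
\end{align*}
\end{proof}

\subsection{Estimates away from the bad regions}

\begin{lemma}\label{lem:concat}
Let $R^{1/2}\leq h\leq l\leq W\leq W'\leq W^2$ and $0\leq\eps'\leq\alpha$. Suppose that (C2) holds at scale $2l$, with constant $\Theta$, throughout $B(x,W'+1)$. Suppose that $\Fine(h,l,W,\eps')$ holds at all sites of this box at distance at least $1000W$ from $\Dcal$. Then $\Fine(h,l,W',\eps'+CW/W')$ holds at $x$.
\end{lemma}

\begin{proof}
For (F1), let $x_i$ be the first site of the path with $\norm{x_i-x}\geq i(W+1)$. Then $\norm{x_{i+1}-x_i}\geq W$. Apply (F1) between $x_i$ and $x_{i+1}$ for $0\leq i<\lfloor W'/(W+1)\rfloor$, omitting the at most $C$ indices for which $x_i$ is within $1000W$ of $\Dcal$.

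For (F2), cut the segment into $\lceil W'/W\rceil$ or fewer parts, each of $\norm\cdot$-length $W$ except possibly the last. At most $C$ parts have their base within $1000W$ of $\Dcal$. Cut each of those into at most $2W/l$ pieces of length at most $l$; by (C2), each piece contributes at most $2\Theta l+h$. Use (F2) on the other parts. When the parts are joined, their times $t_i$ are replaced by $\max\{t_i,t\}$, where $t$ is the final time of the preceding parts. This can only decrease each term.
\end{proof}

Let $d(x)$ be the distance from $x$ to $\Dcal\cup\Omega^c$.

\begin{lemma}\label{lem:clean}
Let $R<r\leq R'$ and $d(x)\geq10r+10R^2$. Then the coarse bounds hold at $x$ at scale $r$ with constant $\Theta_0$. If $r=W_j$, then $\Fine_j$ holds at $x$.
\end{lemma}

\begin{proof}
We use induction on $\lceil\log_2(r/R)\rceil$. By $\Prop(R)$ and the induction hypothesis, $B(x,5r)$ is controlled up to scale $r/2$, and $\Fine_i$ holds there whenever $R^{9/10}\leq W_i\leq r/2$. This box does not contain the origin. All indices $j$ below are large and at most $C\log R$.

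Suppose that $r=W_j$. Apply Lemma~\ref{lem:coarsen} to $\Fine_{j-1}$ with $m=j^2$ at every site of $B(x,2r)$, and then apply Lemma~\ref{lem:concat} with $W'=W_j$. The total loss is at most $C/j^2\leq\eps_j-\eps_{j-1}$. This proves $\Fine_j$.

For the coarse bounds, put $W:=r/200$ and choose $j$ with $W_{j+1}\leq W<W_{j+2}$. By Lemma~\ref{lem:concat}, $\Fine(l_{j-1},l_j,W,\eps)$ holds throughout $B(x,2r)$. Keeping $W$ fixed, apply Lemma~\ref{lem:coarsen} repeatedly, each time with $m=(W/l)^{1/300}$ for the current value of $l$. Stop when $m$ falls below a large constant $m_1$.

The first value of $m$ lies between $j^2$ and $(\log R)^3$, and each application replaces $m$ by $m^{299/300}$. So the hypotheses of the lemma hold at each step, and the total loss is at most $C/m_1\leq\alpha/4$. We obtain
\begin{align*}
 \Fine(h,l,W,\alpha/2)\text{ throughout }B(x,2r),\quad\text{with }W/h\leq C.
\end{align*}

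Let $y$ be a descendant of $x$ at distance at least $r$. Apply (F1) to the initial part of the path from $x$ to $y$. It gives at most $C$ subpaths. By (T2) and Lemma~\ref{lem:harnack}, $L_{J_i}(a_i)\leq2L_{J_i}(x)+W/\lambda$. Hence $L_{\tau(y)}(x)\geq\alpha W/5=r/\Theta_0$, which is (C1).

Suppose that $L_t(z)<r$ for some $z\in B(x,r)$. Cut the segment from $x$ to $z$ into $400$ equal parts, apply (F2) to each, and join them as in Lemma~\ref{lem:concat}. We get $n\leq C$ intervals with $\sum_iL_{t_{i-1},t_i}(y_i)\leq3r$. Use Lemma~\ref{lem:harnack} to compare $x$ with $y_i$ on $[t_{i-1},t_i]\cap[0,t]$ for $i\geq2$, and with $z$ on $[t_n,t]$ if $t_n<t$. Since $y_1=x$, this gives $L_t(x)\leq8r+Cr/\lambda<\Theta_0r$, which proves (C2).
\end{proof}

\subsection{Estimates near the bad regions}
The constant $\Theta_0$ in Lemma~\ref{lem:clean} does not depend on $\Theta$. The next proof uses only the coarse bounds with constant $\Theta_0$, together with Lemmas~\ref{lem:poly} and~\ref{lem:harnack}. Thus the definition of $\Theta$ is not circular.

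\begin{lemma}\label{lem:heal}
The coarse bounds hold with constant $\Theta$ at every site of $B(x_0,2R')$ and every scale $r\in[R'^{1/10},R']$.
\end{lemma}

\begin{proof}
All sites in this proof lie within $CR'$ of $x_0$, and hence far from $\Omega^c$.

\emph{Step 1: paths that avoid $\Dcal$.} Fix $K\geq1$, and let $R^3\leq s\leq R'$. Suppose that a lattice path of length at most $Ks$ joins $y$ to $z$ and stays at distance at least $20s$ from $\Dcal$. Choose sites $y=y_0,\ldots,y_n=z$ on it with $|y_i-y_{i+1}|\leq s/2$ and $n\leq4K$. Let $t_i:=\sigma_{\Theta_0s}(\{y_0,\ldots,y_i\})$.

At time $t_i$, an $s/2$-thick path joins $y$ to $y_{i+1}$, by Lemma~\ref{lem:clean}. Also $L_{t_i,t_{i+1}}(y_{i+1})\leq\Theta_0s$. Applying Lemma~\ref{lem:harnack} on these intervals and after $t_n$, we obtain, for early $t$,
\begin{align*}
 L_t(y)\leq2L_t(z)+10K\Theta_0s.
\end{align*}

For each site $y$ and $s\in[R^4,R']$, choose $y^s\in B(y,s)$ such that each coordinate of $y^s$ differs by at least $s/(2M)$ from the same coordinate of every point of $\Dcal$. Let $|y-z|\leq4s$ and $s'\in\{s,s/16\}$, with $s'\geq R^4$. The path from $y^s$ to $z^{s'}$ made of a horizontal and a vertical segment has length at most $12s$, and stays at distance at least $s/(32M)$ from $\Dcal$. So there is an absolute constant $K_0\geq1$ such that, for early $t$,
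\begin{align}
 L_t(y^s)\leq2L_t(z^{s'})+K_0s.
 \label{eq:relay}
\end{align}

\emph{Step 2: filling a box.} We claim that, for $s\in[R^{400},R']$ and early $t$,
\begin{align}
 L_t(y^s)\geq5K_0s\quad\Longrightarrow\quad B(y,4s)\text{ is heavy at time }t.
 \label{eq:fill}
\end{align}
Let $z\in B(y,4s)$. By \eqref{eq:relay}, $L_t(z^s)\geq2K_0s$. Moreover, $L_t(z^{s'})\geq2K_0s'$ implies $L_t(z^{s'/16})\geq L_t(z^{s'})/4$. Iterating down to $s'\in[R^4,16R^4)$, we get
\begin{align*}
 L_t(z^{s'})\geq s(s'/s)^{1/2}\geq R^{200}>(R+16R^4)^{36}.
\end{align*}
Lemma~\ref{lem:poly} now gives $L_t(z)>R$, which proves the claim.

\emph{Step 3: proof of (C2).} Let $x\in B(x_0,3R')$ and $r\in[R^{15000},R']$. Let $\zeta(s)$ be the first time at which $B(x,2s)$ is heavy. This time is early, and from then on an $s$-thick path joins $x$ to every site of $B(x,s)$. For $s\in[R^{400},R']$, \eqref{eq:fill} gives $L_{\zeta(2s)}(x^s)\leq5K_0s$. By Lemma~\ref{lem:harnack},
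\begin{align*}
 L_{\zeta(s),\zeta(2s)}(x)\leq11K_0s.
\end{align*}
For $s\leq2R^{400}$, Lemma~\ref{lem:poly} gives $L_{\zeta(s)}(x)\leq R^{15000}$. Summing over $s=r/2,r/4,\ldots$, we get $L_{\zeta(r)}(x)\leq(11K_0+1)r$. If $L_t(z)<r$ for some $z\in B(x,r)$, one more application of Lemma~\ref{lem:harnack} gives $L_t(x)<\Theta_1r$, where $\Theta_1:=11K_0+5$. This is (C2) with constant $\Theta_1$.

\emph{Step 4: proof of (C1).} Let $x$ and $r$ be as in the statement, and let $y$ be a descendant of $x$ at distance at least $r$. Choose an integer in $[r/4,r/2]$ that differs by at least $r/(16M)$ from $|x-z|$ for every $z\in\Dcal$. Let $b$ be the first site at that distance from $x$ on the path of descent to $y$, and let $\gamma$ be the part from $x$ to $b$. Then $d(b)\geq r/(16M)$. Lemma~\ref{lem:clean} at scale $r/(400M)$ gives
\begin{align*}
 L_{\tau(y)}(b)\geq(M+2)H,\quad\text{where }H:=\frac r{400M(M+2)\Theta_0}.
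\end{align*}
Put $t_i:=\sigma_{iH}(\{b\})\leq\tau(y)$ for $1\leq i\leq M+2$, and set $q:=H/(3\Theta_1)$ and $q':=q/(100\Theta_0^2)$.

At time $t_1$, the box $B(b,q)$ is heavy by Step 3. So is $B(z,q')$ for every $z\in\gamma$ with $d(z)\geq q/4$. Indeed, either $|z-b|\leq q/2$, or the coarse bounds of Lemma~\ref{lem:clean} apply to $z$ and its descendant $b$ at the scales $q/100$ and $q'$.

Call a point of $\Dcal$ \emph{filled} once the box of radius $q/2$ around it is heavy. At time $t_i$, with $i\leq M+1$, follow $\gamma$ backward from $b$ for as long as it is $q'$-thick, and let $z$ be the last site reached. By Lemma~\ref{lem:harnack}, $L_{t_{i+1}}(z)\geq H/3$. Hence $B(z,q)$ is heavy at time $t_{i+1}$. If $z\neq x$, the next site of $\gamma$ is within $q/4$ of a point of $\Dcal$ that was not filled at time $t_i$, and this point is filled at time $t_{i+1}$. This can happen at most $M$ times. So $z=x$ for some $i$, and $L_{\tau(y)}(x)\geq H/3$.

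The lemma follows with $\Theta:=\max\{\Theta_1,1200M(M+2)\Theta_0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The coarse bounds are given by Lemma~\ref{lem:heal}. Let $R'^{9/10}\leq W_j\leq R'$. Lemma~\ref{lem:clean}, followed by Lemma~\ref{lem:coarsen} with $m=j^2$, shows that $\Fine(l_{j-1},l_j,W_{j-1},\eps_{j-1}+C/j^2)$ holds at every site $x$ with $d(x)\geq1000W_{j-1}$. Lemma~\ref{lem:heal} gives (C2) at scale $2l_j$ throughout $B(x_0,W_j+1)$. Lemma~\ref{lem:concat} now yields $\Fine_j$ at $x_0$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Comparison with first-passage percolation}
Let $T(y,z)$ be the minimum of $\sum_iT_{x_ix_{i+1}}$ over lattice paths from $y$ to $z$. For fixed $y$, it has the same law as in undirected first-passage percolation with exponential weights, since the exploration from $y$ examines each edge only from the endpoint that it reaches first.

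We use two known facts. First, $\E T(0,z)=\mu(z)+o(|z|)$ as $|z|\to\infty$; see \cite[Chapter~2]{ADH}. Second, by \cite{DHS}, for $|z|\geq2$ and $u\geq0$,
\begin{align*}
 \P\bigl(|T(0,z)-\E T(0,z)|\geq u\sqrt{|z|}\bigr)\leq Ce^{-cu}.
\end{align*}

Fix a large number $R_0$, and put $\eps':=\eps/20$. Let $T^x$ be the passage time restricted to paths in $B(x,R_0^2)$. Call $x$ \emph{$0$-bad} if the inequality
\begin{align}
 |T^x(y,z)-\mu(z-y)|\leq\eps'\bigl(|y-z|+R_0^{1/10}\bigr)
 \label{eq:fpp}
\end{align}
fails for some $y,z\in B(x,3R_0)$. This event has probability at most $\exp(-R_0^c)$. Indeed, outside an event of that probability, the same inequality holds for $T$ for all $y\in B(x,3R_0)$ and $z\in B(x,R_0^2+1)$, and then the optimal paths between sites of $B(x,3R_0)$ stay in $B(x,R_0^2)$.

Put $R_{n+1}:=R_n^D$. Call $x$ \emph{$n$-quiet} if no box with center in $B(x,R_n^2)$ and radius at least $R_n^{1/2}$ is faulty.

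\begin{proposition}\label{prop:base}
If $\beta$ is large enough in terms of $R_0$ and $A$, then $\Prop(R_0)$ holds at every site that is $0$-quiet and not $0$-bad.
\end{proposition}

\begin{proof}
Write $R=R_0$, let $x$ be such a site, and consider times $t$ with $\min_{B(x,R^2)}L_t\leq R^2$. Let $\rho$ be a power of two that is large in terms of $R$, and let $\beta\geq(2\rho)^{36}$. By Lemma~\ref{lem:poly}, $L_t\leq R^{80}$ on $B(x,R^2)$ and $L_t\leq(2\rho)^{36}$ on $B(x,\rho+1)$. By \eqref{eq:w} and \eqref{eq:cond}, $w(\rho)$ and the conductances of the crossed edges meeting $B(x,\rho)$ lie in $[\beta,C\beta]$, with $C$ independent of $\rho$.

Suppose that $y$ and $y'$ are joined at time $s\leq t$ by crossed edges inside $B(x,R^2)$. They are then joined by at most $CR^4$ such edges, so $\Res_s(y,y')\leq CR^4/\beta$. By Lemma~\ref{lem:net}(i), at all times in $[s,t]$, every positive function harmonic in $B(x,\rho)$ satisfies
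\begin{align*}
 |\log u(y)-\log u(y')|\leq CR^2\bigl(\log(\rho/R^2)\bigr)^{-1/2}\leq R^{-100}.
\end{align*}
Now fix $\rho$. Since $\Lambda(\rho)\geq\beta^{1/100}$, for large $\beta$ the inequality \eqref{eq:transfer} applies and gives
\begin{align}
 |L_{s,t}(y)-L_{s,t}(y')|\leq R^{-10}.
 \label{eq:equal}
\end{align}

Let $a=x_0,\ldots,x_n=b$ be a path of descent in $B(x,3R)$. Compare $a$ with $x_i$ on $[\tau(x_i),\tau(x_{i+1})]$. By \eqref{eq:parent} and \eqref{eq:equal},
\begin{align}
 L_{\tau(b)}(a)\geq T^x(a,b)-1.
 \label{eq:base1}
\end{align}
Next let $y=x_0,\ldots,x_n=z$ be an optimal path for $T^x(y,z)$. Let $s_i$ be the first time at which $y$ has been visited and the first $i$ edges have been crossed. Then $L_{s_i,s_{i+1}}(x_i)\leq T_{x_ix_{i+1}}$. Comparing $y$ with $x_i$ on $[s_i,s_{i+1}]$ and with $z$ after $s_n$, we get
\begin{align}
 L_t(y)\leq L_t(z)+T^x(y,z)+1.
 \label{eq:base2}
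\end{align}

By \eqref{eq:fpp}, the inequalities \eqref{eq:base1} and \eqref{eq:base2} imply (C1) and (C2) at all scales in $[R^{1/10},R]$. For $\Fine_j$, write $l=l_j\geq R^{1/2}$, $h=l/j^2$ and $W=W_j$.

In (F1), use consecutive subpaths that end on first reaching distance $\lfloor l\rfloor$ from their start. By \eqref{eq:base1}, the $i$th term is at least $(\alpha-3\eps')\norm{b_i-a_i}$, and $\sum_i\norm{b_i-a_i}\geq W-2l$.

In (F2), use segments of length $l$, except for the last. If $t_{i-1}<t_i$, some $z\in\widehat I_i$ has $L_{t_i}(z)\leq h$. By \eqref{eq:base2}, the $i$th term is at most $\alpha\norm{I_i}+3\eps'l$. Both fine bounds follow, since $\eps_j\geq10\eps'$.
\end{proof}

\subsection{The probability of bad regions}
Inductively, call $x$ \emph{$(n+1)$-bad} if at least one of the following holds:
\begin{itemize}
\item some box with center in $B(x,R_{n+1}^2)$ and radius in $[R_n^{1/2},R_{n+1}^{1/2})$ is faulty;
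\item the box $B(x,R_{n+1}^2/2)$ contains $M$ sites that are $n$-bad and at mutual distances at least $10R_n^2$.
\end{itemize}

\begin{proposition}\label{prop:all}
Let $R_0$ be large, and let $\beta$ be as in Proposition~\ref{prop:base}. Almost surely, for all large $r$, $\Prop(r)$ holds at every site of $B(0,r^2)$, and no box with center in $B(0,r^2)$ and radius at least $r^{1/2}$ is faulty.
\end{proposition}

\begin{proof}
We first show that $\Prop(R_n)$ holds at every site that is $n$-quiet and not $n$-bad. The case $n=0$ is Proposition~\ref{prop:base}. Let $x$ be $(n+1)$-quiet and not $(n+1)$-bad. Then all sites of $\Omega=B(x,R_{n+1}^2/2)$ are $n$-quiet. A maximal set of $n$-bad sites of $\Omega$ at mutual distances at least $10R_n^2$ has fewer than $M$ elements. Add the origin to it and apply Proposition~\ref{prop:step}.

We next bound the probability that a site is $n$-bad. An \emph{elementary event} states that a given box is irregular, that a given box is noisy, or that a given site $y$ is $0$-bad; in the last case its box is $B(y,R_0^2)$. Give each elementary event a weight equal to the square root of the bound that we have proved for its probability.

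Consider elementary events whose boxes are at mutual distances at least $3$. Those of the first and third kinds are independent, as they depend on different Poisson processes. Those of the second kind satisfy Proposition~\ref{prop:transfer}. Since $\P(E\cap E')\leq\sqrt{\P(E)\P(E')}$, the probability that they all occur is at most the product of their weights.

By induction, the event that $x$ is $n$-bad is contained in a union of such intersections, all with boxes inside $B(x,2R_n^2)$. Let $q_n$ be the sum of the products of weights over this union. Then $q_0\leq\exp(-R_0^c)$ and
\begin{align*}
 q_{n+1}\leq CR_{n+1}^4\sum_{\rho\geq R_n^{1/2}}e^{-\rho^c}+\bigl(CR_{n+1}^4q_n\bigr)^M.
\end{align*}
Since $M=2D$, induction gives $q_n\leq R_n^{-5D^2}$ when $R_0$ is large.

By the Borel--Cantelli lemma, almost surely, for all large $n$, every site of $B(0,2R_n^{2D^2})$ is $n$-quiet and not $n$-bad. Proposition~\ref{prop:step}, with $R=R_n$, $R'=r$ and $\Dcal=\{0\}$, gives the assertion for $r\in[R_n^D,R_n^{D^2}]$. These intervals cover all large $r$.
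\end{proof}

\subsection{Recurrence and the shape of the range}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eps$ small in terms of $\delta$, then $R_0$, and then $\beta_0$. We work on the event of Proposition~\ref{prop:all}.

If the range were finite, the local time at some site would tend to infinity, contradicting (C2) at large scales. So the range is infinite. Every other visited site is a descendant of the origin, and (C1) gives $L_t(0)\to\infty$. By (C2), $L_t(x)\to\infty$ for every $x$. This proves (i).

Let $t$ be large and put $r:=L_t(0)$. The coarse bounds at scale $2\Theta r$ show that $G_t$ lies in $B(0,2\Theta r)$ and that $L_t\leq Cr$ everywhere. Let $B$ be a box with center $0$ whose radius $\rho$ is a power of two in $[4\Theta r,8\Theta r]$. Choose $j$ with $W_{j+1}\leq r<W_{j+2}$. Then $W_j=o(r)$ and $h:=l_{j-1}\geq r/(\log r)^{700}$, and $\Prop(r)$, including $\Fine_j$, holds throughout $B$. We define heavy boxes and thick paths as in Section~\ref{sec:ren}, with $R=r$.

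Up to time $t$ the whole network lies in $B$, so every function harmonic in $B$ is constant. Suppose that a $\kappa h$-thick path joins $y$ to $0$ at time $s$. By Lemma~\ref{lem:net}(iv), $\Res_s(y,0)\leq(\log r)^{3000}/w(r)$. Hence $(y,\1_0)$ and $(0,\1_y)$ are admissible, and \eqref{eq:transfer} gives
\begin{align}
 |L_{s,s'}(y)-L_{s,s'}(0)|\leq r(\log r)^{-10^4}\quad\text{for }s\leq s'\leq t.
 \label{eq:global}
\end{align}
We apply this to at most $C(r/h)^2$ intervals at a time, so the total error is $o(r)$. All errors below are uniform in $x$.

Let $x$ be visited by time $t$. Cut the path of descent from $0$ to $x$ as in Lemma~\ref{lem:concat}, and apply (F1) to each part. By (T2), (T3) and \eqref{eq:global},
\begin{align}
 r\geq L_{\tau(x)}(0)\geq(\alpha-\eps)\norm x-o(r).
 \label{eq:outer}
\end{align}
After time $\sigma_h(\{x\})$, \eqref{eq:global} applies to $x$ itself, by (T2). Therefore $L_t(x)\leq r-L_{\tau(x)}(0)+o(r)$.

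For any $x\in B$, cut the segment from $0$ to $x$ as in Lemma~\ref{lem:concat}, and apply (F2) to each part. Using \eqref{eq:global}, compare $0$ with $y_i$ on $[t_{i-1},t_i]\cap[0,t]$, and with $x$ during the remaining time. This gives $r\leq(\alpha+\eps)\norm x+L_t(x)+o(r)$, which is trivial for $x\notin B$. We have shown that, for all $x\in\Z^2$,
\begin{align}
 \bigl(r-(\alpha+\eps)\norm x\bigr)_+-o(r)\leq L_t(x)\leq\bigl(r-(\alpha-\eps)\norm x\bigr)_++o(r).
 \label{eq:cone}
\end{align}
Let $t$ be the time of the $n$th jump. Since $\alpha\norm x=\mu(x)$, the inclusions in \eqref{eq:shape} follow from \eqref{eq:outer} and \eqref{eq:cone}, with $r_n=r$.

It remains to count steps. The box $B$ is regular, so \eqref{eq:clock} gives
\begin{align*}
 \ell_n(x)=\sum_{y\sim x}\int_0^tc_s(\{x,y\})\,\mathrm dL_s(x)+o(rw(r)).
\end{align*}
By \eqref{eq:cond}, every edge at $x$ is crossed at most $Crw(r)$ times up to time $t$, and has been crossed at least $r/(2\log r)$ times once $L_s(x)\geq r/\log r$. From then on its conductance is comparable to $w(r)$. Summing over the range and using \eqref{eq:cone}, we find that $n$ is comparable to $r^3w(r)$. By \eqref{eq:slow}, $w(n)$ is comparable to $w(r)$ for large $n$. This proves (ii).

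If $w(k)\sim(\log k)^p$, the same bounds on the crossings give
\begin{align*}
 \ell_n(x)=4w(r)\bigl(L_t(x)+o(r)\bigr).
\end{align*}
Since $\int_{\R^2}(r-\mu(z))_+\,\mathrm dz=|\Bcal|r^3/3$, it follows from \eqref{eq:cone} that $n=(1+O(\eps))\frac43|\Bcal|r^3w(r)$. In particular, $w(r)\sim(\log n/3)^p$. So $r=(1+O(\eps))r_n$, with $r_n$ as in (iii). Together with \eqref{eq:outer} and \eqref{eq:cone}, this proves (iii).
\end{proof}

\appendix
\section{Estimates for planar networks}

Consider a subgraph of $\Z^2$ whose conductances, in the region under consideration, are at most $C_0c_*$. A box is \emph{full} if all its lattice edges are present with conductance at least $c_*/C_0$. Put
\begin{align*}
 \Ecal(v;B):=\frac1{c_*}\sum_{\{y,z\}\subset B}c(\{y,z\})\bigl(v(y)-v(z)\bigr)^2,
\end{align*}
where the sum is over the edges of the subgraph. Let $\bar v(x,s)$ be the mean of $v$ over $B(x,s)$. The following estimates are classical. Part (i) consists of Moser's logarithmic estimate \cite{Moser} and Caccioppoli's inequality, and part (iii) is Lebesgue's oscillation lemma.

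\begin{lemma}\label{lem:net}
Let $s\geq8$. The following hold with $C$ depending only on $C_0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $K\geq2$ and $u>0$ is harmonic in $B(x,Ks)$, then $\Ecal(\log u;B(x,s))\leq C/\log K$. If $0\leq u\leq1$ and $u$ is subharmonic in $B(x,4s)$, then $\Ecal(u;B(x,3s))\leq C$.
\item If $B(x,s)$ is full and contains $B(x',s')$, with $s'\geq0$, then
\begin{align*}
 |\bar v(x',s')-\bar v(x,s)|\leq C\log\Bigl(2+\frac s{1+s'}\Bigr)\Ecal(v;B(x,s))^{1/2}.
\end{align*}
\item If $B(x,s)$ is full and $v$ is a monotone function of a function harmonic in $B(x,s)$, then $v$ oscillates by at most $C\,\Ecal(v;B(x,s))^{1/2}$ on $B(x,s/2)$.
\item Let $K\geq1$. Suppose that a lattice path in $B(x,Ks)$ joins $y$ to $y'$, and that $B(z,s)$ is full for each of its sites $z$. Then
\begin{align*}
 |\bar v(y,s/2)-\bar v(y',s/2)|\leq CK^2\,\Ecal(v;B(x,(K+1)s))^{1/2}.
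\end{align*}
The effective resistance between $y$ and $y'$ is at most $CK^4(\log s)^2/c_*$. If $v$ is as in \textup{(iii)} in $B(y,s)$ and in $B(y',s)$, then the displayed bound also holds for $|v(y)-v(y')|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\chi$ be supported in the box where $u$ is harmonic. Summation by parts against $\chi^2/u$ gives
\begin{align*}
 \sum_{\{y,z\}}c(\{y,z\})u(y)u(z)\Bigl(\frac{\chi(y)}{u(y)}-\frac{\chi(z)}{u(z)}\Bigr)^2=\sum_{\{y,z\}}c(\{y,z\})\bigl(\chi(y)-\chi(z)\bigr)^2.
\end{align*}
Where $\chi(y)=\chi(z)=1$, the summand on the left is at least $c(\{y,z\})(\log u(y)-\log u(z))^2$. Take $\chi$ equal to one on $B(x,s)$ and affine in $\log|\cdot-x|$ between the radii $s$ and $Ks$. Then the right side is at most $Cc_*/\log K$. If $u\geq0$ is subharmonic on the support of $\chi$, then
\begin{align*}
 c_*\Ecal(\chi u;\Z^2)=-\sum_y\chi(y)^2u(y)\Delta u(y)+\sum_{\{y,z\}}c(\{y,z\})u(y)u(z)\bigl(\chi(y)-\chi(z)\bigr)^2,
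\end{align*}
and the first term is nonpositive. A linear cutoff gives the second claim.

For (ii), the Poincar\'e inequality on a square shows that the means over two nested boxes of comparable side lengths differ by at most $C\Ecal(v;B(x,s))^{1/2}$. Apply this along a nested sequence of boxes.

For (iii), let $k\in[s/2,s]$ be an integer. By the maximum principle, the oscillation of $v$ on $B(x,s/2)$ is at most its oscillation on the circuit $\{z:|z-x|=k\}$. Its square is therefore at most $Ck$ times the energy on that circuit. Sum over $k$.

For (iv), take a shortest sequence $y=y_0,\ldots,y_n=y'$ of sites of the path with $|y_i-y_{i+1}|\leq s/2$. Nonconsecutive sites are more than $s/2$ apart, so $n\leq CK^2$. Applying (ii) in each box $B(y_i,s)$ proves the displayed bound. Together with (ii) for $s'=0$ and the Dirichlet principle, it gives the resistance bound. The last claim follows from (iii).
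\end{proof}

\end{document}
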